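\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title{\bf Failure of Nekhoroshev's theorem and the stability time of the actions for the NLS on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonlinear Schr\"odinger equation on the circle with non-zero cubic and quintic terms, and ask for how long the actions of \emph{all} solutions of size $\e$ are almost constant. Although the quartic normal form is integrable and quasi-convex, this time is only $\e^{-4-o(1)}$, even for Gevrey data. In $H^s$ it lies between $\e^{-4}|\log\e|^{s/C}$ and $\e^{-4}|\log\e|^{Cs}$.
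\end{abstract}

\tableofcontents

\section{Introduction}

A basic question on a nearly integrable Hamiltonian system is how long its actions stay close to their initial values. In finite dimension, under a convexity assumption, Nekhoroshev's theorem \cite{N,L} gives an exponentially long time for every initial datum. Its exponents tend to zero as the dimension grows. Whether some version of it holds for all smooth solutions of a nearly integrable PDE, at least over times longer than any power of the small parameter, is an old problem; see \cite{Bpb} and \cite[Section 6]{K}.

The standard test case is the nonlinear Schr\"odinger equation (NLS) in one dimension, near $u=0$. Its Birkhoff normal form of order four is integrable and quasi-convex \cite{KP}, so the actions of a solution of size $\e$ do not move before times of order $\e^{-4}$. Much longer times are known for special data. On an interval, Bambusi \cite{Ba} and P\"oschel \cite{Po} obtained exponential times for data concentrated on finitely many modes, and \cite{Ba} gives times longer than any power of $1/\e$ for entire data of finite order. On the circle, Bourgain \cite{B00} and Bernier, Faou and Gr\'ebert \cite{BFG} reached any power of $1/\e$ for \emph{most} data in $H^s$, with $s$ large. For perturbations of KdV near finite-gap tori see \cite{Hu}.

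In the opposite direction, Bourgain and Kaloshin \cite{BK} found fast diffusion in systems with about $\log(1/\e)$ degrees of freedom. There, as for the lattices of \cite{GG} and the PDEs of \cite{Gi}, the perturbation is chosen for the purpose. The exchanges of energy in \cite{GT,CKSTT,HP} concern given equations, but ones whose leading resonant system already moves the actions. See \cite{CGIS,Ch} for recent work on the different question of the growth of Sobolev norms.

Here we answer the question in the negative, for every NLS on the circle with non-zero cubic and quintic terms. There are Gevrey data of size $\e$ for which the action of a prescribed Fourier mode changes by $c\,\e^2$ in time $\e^{-4-o(1)}$. We also show that all solutions are stable somewhat beyond $\e^{-4}$, and the two bounds have the same form; see Theorem \ref{main}.

Corsi and Procesi \cite{CP} prove subexponential stability of infinite dimensional Diophantine tori. They pass to coordinates adapted to the torus, and then average directly in infinite dimension, with an ultraviolet cutoff tuned to the small parameter. Our proof has two loosely similar steps, in a setting where no Diophantine condition holds.

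The averaging step gives the lower bound. The cutoff is a power of $\log(1/\e)$, and Lochak's periodic approximations \cite{L} replace the Diophantine condition. The high modes are controlled through the third largest index, as in \cite{B00,BFG}.

The adapted coordinates give the upper bound. We construct a curve of highly resonant tori, whose dimension is a power of $\log(1/\e)$. On them the quintic term defines a potential with a ridge, that is, a curve of approximate transversally non-degenerate maxima. The curvature of the ridge is so small that a very weak force keeps an orbit on it, and the ridge is so long that its direction changes by an amount of order one. Since the velocities of the angles are the actions, an orbit which follows the ridge drifts. In coordinates adapted to the ridge, such an orbit is found by Wa\.zewski's retraction argument \cite{W}.

The ridge is the main new ingredient, and some of its parts have relatives elsewhere. We use a self-similar decomposition of the parabola similar to the one in \cite{Y}. We attach Fourier modes to the edges of a graph, so that the resonant Hamiltonian takes the form of a lattice gauge theory \cite{KS}, and we encode linear equations in the triangles of the graph, in the spirit of \cite{DKPZ}. Unwanted resonances are excluded by a generic choice of the modes, as in \cite{CKSTT,HP}. The proofs do not rely on the results of these papers.

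\section{Setting and main result}

Consider the equation
\begin{equation}\label{nls}
\ii u_t+u_{xx}=f(|u|^2)u,\qquad x\in\R/2\pi\Z,
\end{equation}
with $f$ real analytic near $0$. A phase rotation removes $f(0)$, and we assume
\begin{equation}\label{hyp}
f(y)=f_1y+f_2y^2+O(y^3),\qquad f_1\ne0,\quad f_2\neq0 .
\end{equation}
The signs of $f_1,f_2$ are arbitrary. We write $u=\sum_k u_ke^{\ii kx}$, denote by $\|\cdot\|_p$ the $\ell^p$ norm of the coefficients, and set
\[
\|u\|_W^2:=\sum_{k\in\Z}W(k)^2|u_k|^2 .
\]
The weight is of Sobolev or of Gevrey type:
\[
{\rm (S)}\quad W(k)=\max\{1,|k|\}^s,\ \ s\ge3;\qquad\qquad
{\rm (G)}\quad W(k)=e^{|k|^\beta},\ \ 0<\beta\le10^{-3}.
\]
If $\|u(0)\|_W\le\e$ and $\e$ is small, conservation of mass and energy gives a global solution with $\|u(t)\|_{H^1}\le C\e$.

\begin{defi}
For $\eta>0$, the stability time $T_\eta(\e)$ is the supremum of the $T$ such that every solution of \eqref{nls} with $\|u(0)\|_W\le\e$ satisfies
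\[
\sup_{k\in\Z}\big||u_k(t)|^2-|u_k(0)|^2\big|\le\eta\,\e^2\qquad\text{for }|t|\le T.
\]
\end{defi}

\begin{theorem}\label{main}
Assume \eqref{hyp} and set $L=\log(1/\e)$. There are an absolute constant $C_*$ and a number $\eta_0=\eta_0(f,W)>0$ such that, for $0<\eta<\eta_0$ and all sufficiently small $\e$,
\begin{align}
\e^{-4}L^{s/17}&\le T_\eta(\e)\le\e^{-4}L^{C_*s}&&\text{in case {\rm (S)}},\label{sob}\\
\e^{-4}\exp(L^{\beta/5})&\le T_\eta(\e)\le\e^{-4}\exp(L^{501\beta})&&\text{in case {\rm (G)}}.\label{gev}
\end{align}
In both cases $\log T_\eta(\e)/\log(1/\e)\to4$ as $\e\to0$.
\end{theorem}

Call $T_-(\e)$ and $T_+(\e)$ the lower and upper bounds in \eqref{sob}--\eqref{gev}. Theorem \ref{main} follows from the next two statements.

\begin{theorem}\label{stab}
As $\e\to0$, uniformly for $\|u(0)\|_W\le\e$ and $|t|\le T_-(\e)$, one has
\[
\sup_k\big||u_k(t)|^2-|u_k(0)|^2\big|=o(\e^2).
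\]
\end{theorem}

\begin{theorem}\label{drift}
For every $k_0\in\Z$ there is $\eta_0>0$ such that, for all sufficiently small $\e$, there are a solution with $\|u(0)\|_W\le\e$ and a time $0<t\le T_+(\e)$ for which
\[
|u_{k_0}(t)|^2-|u_{k_0}(0)|^2\ge\eta_0\,\e^2 .
\]
\end{theorem}

\begin{rmk}
The drifting solutions are exceptional, as they must be by \cite{B00,BFG}. We do not determine the best constants in the exponents of $L$. We do not treat analytic data, nor the case $f_2=0$, which includes the integrable cubic equation.
\end{rmk}

Below, $C$ and $c$ are positive constants which may depend on $f$ and $W$. Constants which appear as exponents are absolute. On finite dimensional spaces $|\cdot|$ is the Euclidean norm.

\section{Birkhoff Normal Form}

By a \emph{form} of degree $2d$ we mean a real valued function
\[
\sum_{k_1+\dots+k_d=l_1+\dots+l_d}c_{k,l}\,u_{k_1}\cdots u_{k_d}\bar u_{l_1}\cdots\bar u_{l_d},\qquad \sup|c_{k,l}|<\infty .
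\]
One of its monomials is \emph{resonant} if $\sum k_j^2=\sum l_j^2$, and the form is resonant if all its monomials are. The Poisson bracket of two forms is a form. The Hamiltonian vector field of a form is a bounded polynomial for each of the norms $\|\cdot\|_1$, $\|\cdot\|_{H^1}$, $\|\cdot\|_W$, since these define convolution algebras.

Equation \eqref{nls} reads $\ii\dot u_k=\partial H/\partial\bar u_k$, with $H=H_2+H_4+H_6+\dots$. Here $H_2=\sum k^2|u_k|^2$, and $H_4,H_6$ are the forms with constant coefficients $f_1/2$ and $f_2/3$. The following lemma is known (see \cite{KP,BFG}); we include the proof.

\begin{lemma}\label{bnf}
There is an analytic symplectic map $\Psi$ near $0\in H^1$, which preserves $\|\cdot\|_2$ and satisfies $\|\Psi^{\pm1}(u)-u\|\le C\|u\|^3$ for small $u$ both in $H^1$ and for $\|\cdot\|_W$, such that
\[
H\circ\Psi=H_2+f_1\Big(\|u\|_2^4-\frac12\sum_k|u_k|^4\Big)+Z_6+R_8 .
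\]
The vector field of $R_8$ is $O(\|u\|_{H^1}^7)$ in $H^1$, and $Z_6$ is a resonant form of degree six. After collecting equal terms, each resonant monomial with six distinct indices has coefficient $12f_2$ in $Z_6$.
\end{lemma}

\begin{proof}
We remove the non-resonant monomials of degree four and six by two Lie transforms. The divisors are non-zero integers, so the generating functions $G_4,G_6$ are forms, and the bounds follow. A quartic monomial is resonant only if $\{k_1,k_2\}=\{l_1,l_2\}$, which gives the quartic term. Moreover $Z_6$ is the resonant part of $H_6+\frac12\{H_4^{\rm nr},G_4\}$, where $H_4^{\rm nr}$ is the non-resonant part of $H_4$.

Take a resonant monomial with six distinct indices. The contribution of $H_6$ is $36f_2/3$. Since $k_1^2+k_2^2-l^2-(k_1+k_2-l)^2=-2(k_1-l)(k_2-l)$, the contribution of the bracket is a constant times
\[
\sum_{j=1}^3\sum_{a<b}\frac1{(k_a-l_j)(k_b-l_j)}=\sum_{j=1}^3\frac{k_1+k_2+k_3-3l_j}{\prod_a(k_a-l_j)} .
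\]
By resonance, the polynomials $\prod_a(k_a-y)$ and $\prod_a(l_a-y)$ differ by a constant. So the three denominators on the right are equal, while the numerators add up to zero.
\end{proof}

Fix $K>0$ and set
\[
\e_1=\frac{\e}{2K},\qquad \mu=\frac{24|f_2|}{|f_1|}\,\e_1^2 .
\]
Given a solution with $\|u(0)\|_W\le\e$, define
\[
z_k(|f_1|\e_1^2t)=\e_1^{-1}e^{\ii(k^2+2f_1\|u\|_2^2)t}\,(\Psi^{-1}u(t))_k ,
\]
and replace $z$ by $\bar z$ if $f_1<0$. From now on $t$ is the new time. By Lemma \ref{bnf},
\begin{equation}\label{model}
\dot z_k=\ii\frac{\partial\HH}{\partial\bar z_k}+r_k(t),\qquad \HH=\frac12\sum_k|z_k|^4+\mu Z(z),\qquad \|r(t)\|_{1}\le C\mu^2 .
\end{equation}
Here $Z$ is a resonant form of degree six. In it, the resonant monomials with six distinct indices all have the same coefficient, equal to $1/2$ or to $-1/2$. For all times,
\begin{equation}\label{apriori}
\|z\|_2\ \text{is constant},\qquad \|z\|_1+\|z\|_{H^1}\le C,\qquad |u_k|^2=\e_1^2\big(|z_k|^2+O(\mu)\big).
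\end{equation}
One has $\|z(0)\|_W\le4K$. Conversely, every $z(0)$ with $\|z(0)\|_W\le K$ arises in this way, and $z(t)$ depends continuously on it. A time $\Lambda/\mu$ for \eqref{model} is a time of order $\Lambda\e^{-4}$ for \eqref{nls}.

\section{Ultraviolet cutoff and averaging}

In this section we prove Theorem \ref{stab}. By time reversal we may assume $t\ge0$. Take $K=1/4$ and set
\[
N=\big\lfloor\sqrt{\log(1/\mu)}\big\rfloor,\qquad b=\frac1{W(\sqrt N/2)},\qquad J=(|z_k|^2)_{|k|\le N}.
\]
Let $z^>$ be the restriction of $z$ to $|k|\ge\sqrt N/2$. Then $\|z^>(0)\|_2\le b$. Also $Nb\to0$ as $\mu\to0$, and $b\ge\mu^{1/100}$ for small $\mu$.

\begin{lemma}\label{speed}
If $\|z^>\|_2\le2b$ on $[0,t]$, then $|J(t)-J(0)|\le C\mu t\,b^{5/2}+b^5$.
\end{lemma}

\begin{proof}
Consider a resonant sextic monomial which is not a product of actions. Its two triples of indices are disjoint, since otherwise a resonant quartic monomial would remain. Order its indices as $|n_1|\ge|n_2|\ge\dots$ and suppose $|n_1|>N$. If $n_1,n_2$ lie in different triples and $n_1=-n_2$, the linear relation gives $2N\le4|n_3|$. In all other cases the quadratic relation gives $N\le4n_3^2$. So three of the factors come from $z^>$. By Young's inequality and $\|z^>\|_1^2\le C\|z^>\|_2\|z\|_{H^1}$, the sum of the absolute values of all these terms of $Z$ is at most $Cb^{5/2}$. Therefore
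\[
\dot J=-\ii\mu\sum_Y\ell_Y\,Y+O(\mu b^{5/2}),\qquad \dot Y=\ii(\ell_Y\cdot J)Y+O(\mu),\qquad \dot J=O(\mu).
\]
Here $Y$ runs over the $O(N^6)$ terms of $Z$ with all indices in $[-N,N]$, and $\ell_Y\in\Z^{2N+1}$ is the exponent of $z$ minus that of $\bar z$.

Fix a time $t_0$. We apply Dirichlet's approximation theorem to $\lceil\mu^{-1/20}\rceil J(t_0)$. Since $(C\sqrt N)^{2N+1}=\mu^{-o(1)}$, we find an integer $q\in[\mu^{-1/20},\mu^{-1/10}]$ and $\omega\in q^{-1}\Z^{2N+1}$ with
\[
|J(t_0)-\omega|\le d:=\frac1{100q}.
\]
Suppose that $|J-\omega|\le2d$ on $[t_0,t_0+\Delta]$. Set $c_Y=1$ if $\ell_Y\cdot\omega=0$. Otherwise $|\ell_Y\cdot J|\ge1/(2q)$, and we set $c_Y=\ell_Y\cdot(J-\omega)/(\ell_Y\cdot J)$. In both cases $|c_Y|\le1$ and $|\dot c_Y|\le C\mu q$, and
\[
\frac{d}{dt}\frac{|J-\omega|^2}2=-\mu\sum_Yc_Y\big(\dot Y+O(\mu)\big)+O(d\mu b^{5/2}).
\]
If $|J-\omega|=2d$ at time $t_0+\Delta$, an integration by parts gives
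\[
d^2\le CN^6\mu(1+\mu q\Delta)+Cd\mu b^{5/2}\Delta .
\]
Since $N^6\mu=o(d^2)$ and $N^6\mu q\le db^{5/2}$, this implies $d\le C\mu b^{5/2}\Delta$.

Start from $t_0=0$ and repeat the argument at each exit time. On each completed interval, $J$ moves by at most $3d\le C\mu b^{5/2}\Delta$. On the last, incomplete one it moves by at most $3d\le\mu^{1/20}\le b^5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\mu t\le b^{-1/4}$. As long as $\|z^>\|_2\le2b$, Lemma \ref{speed} gives $|J(t)-J(0)|\le Cb^{9/4}$. By conservation of mass,
\[
\|z^>(t)\|_2^2\le b^2+CN^{1/4}b^{9/4}\le2b^2 .
\]
So the assumption persists, and every $|z_k|^2$ changes by $O(b^2)$. Finally $b^{-1/4}\ge cL^{s/16}$ in case (S) and $b^{-1/4}\ge\exp(cL^{\beta/4})$ in case (G). We conclude by \eqref{apriori}.
\end{proof}

\section{The resonant tori}

Let $n$ be a large integer and set
\begin{equation}\label{M}
M=M(n):=n^{500}\,W(n^{500})^2,\qquad\text{so that}\quad \log M=o(n).
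\end{equation}
We write $P$ for a power $M^C$ with absolute exponent, which may change from line to line. A quantity is \emph{negligible} if it is $O(M^{-A})$ for every $A$; an example is $3^{-n}$.

Given a finite set $S\subset\Z$ and a finite set $\RR\subset\{0,\pm1\}^S$, define for $I\in\R_+^S$ and $\theta\in\R^S$
\[
a_\ell(I)=\prod_{k:\,\ell_k\ne0}\sqrt{I_k},\qquad U=\sum_{\ell\in\RR}a_\ell(I)\cos(\ell\cdot\theta),\qquad F=-\nabla_\theta U .
\]

\begin{theorem}\label{ridge}
There are constants $K_0,\delta>0$ such that for all large $n$ one can find sets $S,\RR$ of cardinality at most $P$, a subspace $E\subset\R^S$ containing $\RR$ and orthogonal to $\one=(1,\dots,1)$, a linear form $\chi$ on $E$ of norm at most $C$, a vector $j\in E^\perp$, and a $C^{1,1}$ curve $\gamma:\R\to E$ of unit speed, with the following properties. Set
\[
v(\s)=\gamma'(\s),\qquad I^*(\s)=j+v(\s),\qquad E_0=\ker\chi,
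\]
and let $\Pi_\s$ be the orthogonal projection onto $v(\s)^\perp$.
\begin{enumerate}
\item[(a)] Each $\ell\in\RR$ has six non-zero entries. In the variables $z_k=\sqrt{I_k}e^{\ii\theta_k}$, the resonant sextic monomials with indices in $S$ are the products of actions and the monomials $a_\ell e^{\pm\ii\ell\cdot\theta}$, $\ell\in\RR$, which are all different. There is $\theta^0$ with $\ell\cdot\theta^0\equiv\pi \pmod{2\pi}$ for all $\ell\in\RR$.
\item[(b)] One has $|\gamma''|\le n9^{-n}$, $\ \chi(v)\ge c$, $\ I_k^*\ge1/P$ and $\sum_{k\in S}W(k)^2I^*_k\le K_0^2$.
\item[(c)] If $\xi\in E_0$ and $\delta/2\le|\Pi_\s\xi|\le\delta$, then $\xi\cdot F(I^*(\s),\gamma(\s)+\xi)\ge1/P$.
\item[(d)] There are $k_*\in S$ with $|k_*|\le C$ and $\s_1\in(0,C9^n]$ such that $I^*_{k_*}(\s_1)-I^*_{k_*}(0)\ge c$.
\end{enumerate}
\end{theorem}

The tori are the sets $\{I=I^*(\s)\}$, and $\gamma$ is the ridge. Note that $\chi(v)\ge c$ implies
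\begin{equation}\label{equiv}
|\Pi_\s\xi|\le|\xi|\le C|\Pi_\s\xi|\qquad\text{for }\xi\in E_0 .
\end{equation}
The rest of this section is the proof of Theorem \ref{ridge}.

\subsection{A chain of rotators}

Let $Q$ be the $4$-periodic $C^{1,1}$ function equal to $y^2$ on $[-1,1]$ and to $2-(y-2)^2$ on $[1,3]$. Between consecutive odd integers $Q$ is a polynomial with integer coefficients, and $Q''=\pm2$ changes sign at each odd integer.

Fix $\iota\in\{0,1\}$. Near any point $y_0$ we can choose $\iota'\in\{0,1\}$ and $\varsigma=\pm1$ so that
\begin{equation}\label{affine}
9Q(y+\iota)-\varsigma Q(3y+\iota')=\alpha y+\alpha',\qquad\alpha,\alpha'\in\Z .
\end{equation}
Indeed, if $y_0+\iota$ is an odd integer take $\iota'=\iota$, so that both second derivatives change sign at $y_0$. Otherwise take $\iota'$ such that $3y_0+\iota'$ is not an odd integer. Then choose $\varsigma$ so that the second derivatives cancel. Translating $y_0$ by $4$ changes only $\alpha'$.

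For each $\iota$, cover $\R/4\Z$ by finitely many open arcs on which \eqref{affine} holds. Fix Lipschitz cutoffs with values in $[0,1]$, supported in these arcs, such that at each point one of them equals $1$. These data do not depend on $n$.

Consider the vectors $x=(\chi_0,(\psi_{i,\iota}))$, with $0\le i\le n$ and $\iota\in\{0,1\}$, and the linear forms $\chi_i=3^{-i}\chi_0$, $0\le i\le2n$, which we call \emph{clocks}. Define a path $x(\tau)$, $\tau\in\R$, by
\[
\chi_0=\frac\pi2\tau,\qquad \psi_{i,\iota}=2\pi\,9^{n-i}Q(y_i+\iota),\qquad y_i=3^{i-2n}\tau=\frac2\pi\chi_{2n-i}.
\]
In this section a dot denotes $d/d\tau$. We have
\begin{equation}\label{vel}
\dot\chi_i=\frac\pi23^{-i},\qquad\dot\psi_{i,\iota}=2\pi3^{-i}Q'(y_i+\iota),\qquad|\ddot x|_\infty\le4\pi9^{-n}.
\end{equation}

We now introduce $O(n)$ \emph{switches}. A switch $m$ of level $i$ consists of a linear form $\rho_m(x)$ and a $2\pi$-periodic function $A_m$ of the clock $\chi_{2n-i}$. For $i<n$ there is one switch for each $\iota$ and each arc:
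\[
\rho_m=\psi_{i,\iota}-\varsigma\psi_{i+1,\iota'}-4\alpha\chi_{i+2},\qquad A_m=\text{the cutoff of the arc at }\tfrac2\pi\chi_{2n-i}.
\]
For $i=n$ there is one for each $\iota$:
\[
\rho_m=\psi_{n,\iota},\qquad A_m=\exp\big(-2\pi\ii\,Q(\tfrac2\pi\chi_n+\iota)\big).
\]

\begin{lemma}\label{chain}
The value $b_m(\tau)$ of $A_me^{\ii\rho_m}$ at $x(\tau)$ belongs to $[0,1]$. For every $\tau$ and every vector $X$ with $\chi_0(X)=0$,
\[
\sum_mb_m(\tau)\rho_m(X)^2\ge\frac{|X|_\infty^2}{n+1}.
\]
\end{lemma}

\begin{proof}
At level $n$ we have $b_m=1$. At level $i<n$, if $y_i$ lies in the arc then \eqref{affine} gives
\[
\psi_{i,\iota}-\varsigma\psi_{i+1,\iota'}\equiv2\pi9^{n-i-1}\alpha y_i=4\alpha\chi_{i+2}\pmod{2\pi}.
\]
So $b_m$ is the value of the cutoff. Now start from any $(i,\iota)$ and follow switches with $b_m(\tau)=1$ until level $n$. This writes $\psi_{i,\iota}(X)$ as a signed sum of at most $n+1$ of the corresponding $\rho_m(X)$. The Cauchy--Schwarz inequality concludes the proof.
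\end{proof}

Next we describe these linear forms by equations $V+V'=V''$, each in three distinct variables. The components of $x$ are the \emph{free} variables, and the $\chi_i$ and $\rho_m$ are variables too.

At each level $i\in\{0,\dots,2n\}$ we add three variables $O,O',O''$ with the equations $O+O'=O''$, $O'+O''=O$, $O''+O=O'$, which force them to vanish. An equation $V+O=V'$ then makes a copy of $V$. With a bounded number of copies, sums and differences we impose $\chi_i=3\chi_{i+1}$, if $i<2n$, and the definitions of the $\rho_m$ of level $i$. Finally we add for each switch the equation
\begin{equation}\label{port}
\rho_m+O=\rho_m' ,
\end{equation}
with a new variable $\rho_m'$. The variables $\chi_i$, $\psi_{i,\iota}$, and the auxiliary variables and equations just introduced, are given level $i$.

Each level has a bounded number of variables and equations, and an equation of level $i$ only involves levels $i,i+1,i+2$. The solutions of the system are $V=\lambda_V(x)$, for linear forms $\lambda_V$. By \eqref{vel}, a variable $V$ of level $i$ satisfies
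\begin{equation}\label{forms}
|\lambda_V(x)|\le C|x|_\infty,\qquad|\lambda_V(\dot x(\tau))|\le C3^{-i}.
\end{equation}
Since errors are divided by $3$ in passing from $\chi_i$ to $\chi_{i+1}$, we also have:
\begin{equation}\label{robust}
\begin{gathered}
\text{if the free variables vanish and the equations hold up to errors }\varphi,\\
\text{then all the variables are }O(\varphi).
\end{gathered}
\end{equation}

\subsection{The graph}

We shall build a simple graph, and $S$ will be the set of its oriented edges. Lemma \ref{sites} identifies this set with a subset of $\Z$. For $\theta\in\R^S$, the \emph{angle} of an oriented edge $e$ is $\theta_e-\theta_{\bar e}$, where $\bar e$ is the reversed edge. We identify a closed walk $\Gamma$ with the vector $\sum_{e\in\Gamma}(\mathbf 1_e-\mathbf 1_{\bar e})$, so that $\Gamma\cdot\theta$ is the sum of the angles along $\Gamma$. For a triangle we call this sum its \emph{flux}. The set $\RR$ will consist of all triangles, each with one orientation.

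\medskip\noindent
{\it The core.} For each variable $V$ take a cycle $\Gamma_V$ of length $13$. For each equation $V+V'=V''$ take a \emph{block}: the graph on $\Z/13\Z$ in which two vertices are adjacent if they differ by $\pm1$, $\pm3$ or $\pm4$. All these graphs are disjoint. The triangles of a block are $(l,l+1,l+4)$ and $(l,l+3,l+4)$. Its edges form three cycles $\Gamma_1,\Gamma_3,\Gamma_4$ of length $13$, with steps $1,3,4$.

We join these cycles to $\Gamma_V,\Gamma_{V'},\Gamma_{V''}$ respectively by \emph{collars}. The collar between cycles $(p_l)$ and $(p'_l)$ is the zigzag cycle $\dots\to p_l'\to p_l\to p'_{l+1}\to\dots$. As the three variables are distinct, the only triangles created by the collars are $(p_l,p'_l,p'_{l+1})$ and $(p_l,p_{l+1},p'_{l+1})$. Vertices and edges of the core inherit the level of their variable or equation.

\medskip\noindent
{\it The junctions.} The functions $A_m$ are uniformly Lipschitz and bounded by $1$. Their Fej\'er means give
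\[
A_m(y)=\sum_{|k|\le n^4}A_{m,k}e^{\ii ky}+O(n^{-3}),\qquad|A_{m,k}|\le1 .
\]
For $o=(m,k,r)$ with $r\in\{0,\dots,12\}$, set $c_o=1+\frac2{13}{\rm Re}(A_{m,k}e^{-2\pi\ii r/13})\in[\frac12,2]$. Then, for each $m$,
\begin{equation}\label{fourier}
\sum_{k,r}c_{(m,k,r)}\,e^{\ii(ky+2\pi r/13)}=A_m(y)+O(n^{-3}).
\end{equation}
For each such $o$, with $m$ of level $i$, add a vertex also called $o$. Join it to the vertices $0$ and $1$ of the block of \eqref{port} by two edges, its \emph{legs}. Join it also to one vertex $o'$ of the cycle of the clock $\chi_{2n-i}$. This creates exactly one triangle, the \emph{junction} $\ell_o=(0,1,o)$.

Let $\Gamma_o$ be the hexagon $o\to0\to10\to7\to4\to1\to o$. Consider the closed walk which runs $13$ times along $\Gamma_o$, goes to $o'$, runs $-k$ times along the cycle of the clock, and returns to $o$; for $k=0$ we omit the excursion to $o'$. Its vector is
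\begin{equation}\label{walk}
13\,\Gamma_o-k\,\Gamma_{\chi_{2n-i}} .
\end{equation}
We fill this walk with a disc, as in Lemma \ref{disc}. The graph is now complete, and it has $O(n^9)$ vertices and edges. All triangles other than the junctions are called \emph{stiff}.

\medskip\noindent
{\it The space $E$.} Let $E$ be the span of the stiff triangles and the cycles $\Gamma_V$, and let $\Pi$ be the orthogonal projection onto $E$. Vectors of $E$ are odd under $e\mapsto\bar e$, so $E$ is orthogonal to all even vectors, among them $\one$.

Modulo triangles of a collar, the collar and the two cycles which it joins are equal. So they all lie in $E$. By \eqref{walk} and Lemma \ref{disc}, $\Gamma_o\in E$. The difference $\ell_o-\Gamma_o$ is the pentagon with steps $1,3,3,3,3$ in a block. Exchanging its first two steps changes it by two triangles and translates it by $3$. So its thirteen translates agree modulo stiff triangles, and their sum is $\Gamma_1+4\Gamma_3$. Hence $\ell_o\in E$, and $\RR\subset E$.

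For $\xi\in E$, let $X(\xi)$ be the vector of the numbers $\Gamma_V\cdot\xi/13$ with $V$ free, and let $\chi(\xi)$ be its component $\chi_0$. Let $\varphi(\xi)$ be the largest absolute value of the flux of $\xi$ through a stiff triangle.

Given $x$, let $\Theta(x)$ be the odd vector with the following angles. They equal $\lambda_V(x)$ on the edges of $\Gamma_V$ and of the cycles joined to it, $\lambda_V(x)/2$ on the edges of the corresponding collars, and zero outside the core. This vector is a combination of the cycles just named, so $\Theta(x)\in E$. All its fluxes in the core vanish. If $\chi_0(x)=0$, it also vanishes along the walks \eqref{walk}, because the edges of step $3$ in the block of \eqref{port} carry the variable $O$. Thus
\begin{equation}\label{Theta}
\begin{gathered}
X(\Theta(x))=x,\qquad\ell_o\cdot\Theta(x)=\rho_m(x),\qquad|\Theta(x)|\le C\sqrt n\,|x|_\infty,\\
\varphi(\Theta(x))=0\quad\text{if }\chi_0(x)=0 .
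\end{gathered}
\end{equation}

\begin{lemma}\label{cond}
For $\xi\in E_0$ one has $|\xi-\Theta(X(\xi))|\le n^C\varphi(\xi)$.
\end{lemma}

\begin{proof}
By \eqref{Theta} we may assume $X(\xi)=0$. Write $\varphi=\varphi(\xi)$. It suffices to find $\theta$ with $|\theta|\le n^C\varphi$ which has the same scalar products as $\xi$ with the generators of $E$, for then $\xi=\Pi\theta$.

In a block, $\Gamma_1+\Gamma_3-\Gamma_4$ is the sum of the triangles $(l,l+1,l+4)$. So the numbers $\Gamma_V\cdot\xi/13$ solve the equations up to $O(\varphi)$, and they are $O(\varphi)$ by \eqref{robust}. We take them as the angles of $\theta$ on the edges of $\Gamma_V$.

On a block with its three collars we must now solve a linear system for the remaining angles, with the fluxes of $\xi$ prescribed. It has a solution: add to the angles of $\xi$ the gradient of a function on the vertices which makes them constant on each of the three disjoint cycles $\Gamma_V$. The matrix of the system is the same for all blocks, so there is a solution of size $O(\varphi)$.

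By \eqref{walk} and Lemma \ref{disc}, $|\Gamma_o\cdot\xi|\le n^C\varphi$. We put angle zero on $o\to0$ and $o\to o'$, and choose the angle on $1\to o$ so that $\Gamma_o\cdot\theta=\Gamma_o\cdot\xi$. Then we fill the disc with the fluxes of $\xi$, by Lemma \ref{disc}.
\end{proof}

\subsection{The ridge}

Let $\theta^*(\tau)$ be the odd vector which equals $\Theta(x(\tau))$ on the core and is extended as follows. The angle is $k\chi_{2n-i}(\tau)+2\pi r/13$ on $1\to o$, and zero on $o\to0$ and $o\to o'$. The sum of the angles along \eqref{walk} is then $2\pi r$. We fill the disc by Lemma \ref{disc}, with flux $2\pi r$ in one triangle and zero in the others. So all stiff fluxes of $\theta^*$ lie in $2\pi\Z$, and
\begin{equation}\label{jflux}
\ell_o\cdot\theta^*(\tau)=\rho_m(x(\tau))+k\chi_{2n-i}(\tau)+2\pi r/13 .
\end{equation}
The angles outside the core are affine functions of clocks of level at least $n$. Hence
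\begin{equation}\label{tangent}
\Pi\dot\theta^*=\Theta(\dot x)+\text{a constant vector of size }O(n^C3^{-n}).
\end{equation}
By \eqref{vel}, \eqref{forms} and \eqref{Theta}, we get $c\le|\Pi\dot\theta^*|\le C$, $\ \chi(\Pi\dot\theta^*)=\pi/2$ and $|\Pi\ddot\theta^*|\le C\sqrt n\,9^{-n}$.

Let $\gamma(\s)$ be the curve $\Pi\theta^*$, parametrized by arc length with $\s=0$ at $\tau=0$. Up to negligible errors, $|v_e|\le C_03^{-i}$ on core edges of level $i$, and $v_e=0$ on the other edges.

We define the even vector $j$ by
\[
j_e=\begin{cases}
2C_03^{-i}+M^{-1}&\text{on core edges of level }i,\\
(Rc_o/j_{e(m)})^{1/2}&\text{on the two legs of }o=(m,k,r),\\
M^{-1}&\text{on all other edges.}
\end{cases}
\]
Here $e(m)$ is the edge $0\to1$ in the block of \eqref{port}, and $R=M^{-B_1}$ with a large absolute constant $B_1$. On the legs $c\sqrt R\le j_e\le M^{-1}$. On every edge $|v_e|\le j_e/2$ for large $n$.

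\begin{proof}[Proof of Theorem \ref{ridge}]
Number the vertices of the core first, by increasing level, and then the others. Apply Lemma \ref{sites}. This gives (a), where $\theta^0$ equals $\pi$ on one orientation of each edge and $0$ on the other.

Core edges of level $i$ correspond to integers $|k|\le C(i+1)^{48}$. Moreover $|k|\le n^{500}$ on $S$, and $\#S\le n^{500}$. By \eqref{M},
\[
\sum_{k\in S}W(k)^2I_k^*\le C\sum_{i\ge0}3^{-i}W\big(C(i+1)^{48}\big)^2+2 ,
\]
and the series converges in both cases (S) and (G). The other claims in (b) have already been checked.

For (d), let $k_*$ be an edge of the cycle of $\psi_{0,0}$ and let $\s_1$ correspond to $\tau=9^n$. By \eqref{vel}, $\dot\psi_{0,0}$ equals $0$ at $\tau=0$ and $4\pi$ at $\tau=9^n$. The claim follows from \eqref{tangent}.

It remains to prove (c). Write $X=X(\xi)$ and $\varphi=\varphi(\xi)$. By \eqref{equiv}, if the constant $\delta$ is small then $\varphi\le1$ and $|\rho_m(X)|\le1$ for all $m$. We have
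\[
\xi\cdot F=\sum_{\ell\in\RR}a_\ell\,(\ell\cdot\xi)\sin(\ell\cdot\gamma+\ell\cdot\xi),\qquad a_\ell=\prod_{e}\sqrt{j_e^2-v_e^2},
\]
where the product is over the three sides of $\ell$. A stiff triangle contains at most one leg, so its amplitude is at least $c\sqrt RM^{-2}$. Also $\ell\cdot\gamma\in2\pi\Z$ for such a triangle. So the stiff triangles contribute at least $c\sqrt RM^{-2}\varphi^2$.

Up to a negligible error, the amplitude of $\ell_o$ is $Rc_o\vartheta_m$, where
\[
\vartheta_m=(1-v_{e(m)}^2/j_{e(m)}^2)^{1/2}\in[\tfrac12,1]
\]
does not depend on $k$ and $r$. By Lemma \ref{cond} and \eqref{Theta}, $\ell_o\cdot\xi=\rho_m(X)+O(n^C\varphi)$. By \eqref{jflux} and \eqref{fourier}, the junctions therefore contribute
\[
R\sum_m\vartheta_m\,\rho_m(X)\Big(b_m(\tau)\sin\rho_m(X)+O(n^{-3})\Big)+O(Rn^C\varphi)+O(Rn^{-3}).
\]
Lemma \ref{chain} now gives
\[
R^{-1}\xi\cdot F\ge cM^{B_1/2-2}\varphi^2+\frac{|X|_\infty^2}{4(n+1)}-Cn^{-2}|X|_\infty-n^C\varphi-Cn^{-3}.
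\]
Since $M\ge n$, for $B_1$ large the two linear terms are absorbed by half of the quadratic ones, at the cost of $O(n^{-3})$. By Lemma \ref{cond} and \eqref{Theta}, $|\xi|^2\le Cn|X|_\infty^2+n^C\varphi^2$. So
\[
\xi\cdot F\ge R\,\big(cn^{-2}|\xi|^2-Cn^{-3}\big).
\]
As $|\xi|\ge\delta/2$, this is at least $1/P$ for large $n$.
\end{proof}

\section{Adapted coordinates and drift}

We now prove Theorem \ref{drift}. We use \eqref{model} with $K=2K_0$. Two more large absolute constants are needed: first we choose $B_2$, and then $B_3$. The exponents in the symbol $P$ do not depend on them. Given a small $\mu$, let $n$ be the least positive integer with $\mu9^n\ge M(n)^{B_2}$, and set
\begin{equation}\label{param}
\Lambda=\mu9^n\in[M^{B_2},9M^{B_2}],\qquad\varrho=M^{-B_3}.
\end{equation}
Then $n$ is comparable with $L$, the number $\mu$ is negligible, and $|\gamma''|\le nM^{-B_2}\mu$.

\subsection{The coordinates}

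We first detune the modes outside $S$. Since $\one\perp E$, we may replace $j$ by $j+\lambda\one$ with $0\le\lambda\le\lambda_1$. If $\lambda_1=1/P$ is small enough, property (c) persists with a larger $P$, and each $I_k^*$ grows at most by a factor $2$. Let $\nu\in\Z^S$ satisfy $\|\nu\|_1\le5$ and $\nu\cdot\one\neq0$. For every real $y$,
\[
\int_0^{\lambda_1}\frac{d\lambda}{|y+\lambda\,\nu\cdot\one|+\varrho^{3/2}}\le C|\log\varrho| .
\]
There are at most $P$ such $\nu$. By Fubini's theorem we can fix $\lambda$ so that, for all of them,
\begin{equation}\label{detune}
\int_0^{\s_1}\frac{d\s}{|\nu\cdot I^*(\s)|+\varrho^{3/2}}\le P\,9^n|\log\varrho| .
\end{equation}

Write $z_k=\sqrt{I_k}e^{\ii\theta_k}$ for $k\in S$, with $\theta(t)\in\R^S$ continuous, and let $w$ be the restriction of $z$ to $\Z\setminus S$. By (a), after translating $\theta$ by $\theta^0$ if necessary,
\[
Z=Z_0(I)+U(I,\theta)+\sum_{\|\nu\|_1\le5}Y_\nu .
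\]
Here $Y_\nu$ collects the monomials which contain a factor $w_k$ or $\bar w_k$ and depend on $\theta$ through $e^{\ii\nu\cdot\theta}$.

Set $q=\Pi\theta$ and $p=\Pi I$. The functions $U$ and $F$ depend on $\theta$ only through $q$, and $F\in E$. Since $\chi(v)\ge c$, we can write in a unique way
\[
q=\gamma(\s)+\xi,\qquad\xi\in E_0 .
\]
We put $p^\perp=\Pi_\s p$ and abbreviate $v=v(\s)$.

We consider the family of initial data
\begin{equation}\label{data}
\theta(0)=\gamma(0)+\xi_0,\qquad I(0)=I^*(0)+\sqrt\mu\,\Pi_0\xi_0,\qquad w(0)=0,
\end{equation}
where $\xi_0$ ranges over the solid ellipsoid $\mathcal B=\{\xi_0\in E_0:|\Pi_0\xi_0|\le\delta\}$. They satisfy $\|z(0)\|_W\le K$.

\begin{lemma}\label{boot}
For the data \eqref{data}, as long as $|\Pi_\s\xi|\le2\delta$ and $\s\le\s_1$, one has
\begin{equation}\label{star}
\|w\|_2\le\varrho,\qquad|I-I^*(\s)|\le\varrho^{3/2},
\end{equation}
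as well as $\frac12\le\dot\s\le2$ and $|p^\perp|+|\dot\xi|\le P\sqrt\mu$.
\end{lemma}

\begin{proof}
We assume \eqref{star} on $[0,t]$ and improve it. By (b), $I_k\ge1/P$ for $k\in S$. By Young's inequality $Y_\nu=O(\varrho)$. If $\nu\cdot\one=0$, each monomial of $Y_\nu$ has at least two factors from outside $S$, and $Y_\nu=O(\varrho^2)$. Equation \eqref{model} gives
\begin{equation}\label{eqs}
\begin{gathered}
\dot\theta=I+O(P\mu),\qquad\dot I=\mu F-\ii\mu\sum_\nu\nu Y_\nu+O(\mu^2),\\
\dot Y_\nu=\ii(\nu\cdot I)Y_\nu+O(\varrho^3).
\end{gathered}
\end{equation}
In particular $\dot\s=\chi(\dot q)/\chi(v)=1+O(\varrho^{3/2})$. So $t\le2\s_1$ and $\mu t\le C\Lambda$.

\smallskip\noindent{\it The modes outside $S$.} Let $\nu\cdot\one\ne0$ and $\Omega=\nu\cdot I$. By \eqref{eqs},
\[
Y_\nu=\frac{\varrho^3}{\Omega^2+\varrho^3}\,Y_\nu-\frac{\ii\,\Omega}{\Omega^2+\varrho^3}\big(\dot Y_\nu+O(\varrho^3)\big).
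\]
We multiply by $\mu$ and integrate in time. The term with $\dot Y_\nu$ is integrated by parts; since $\dot\Omega=O(P\mu)$, it gives $O(P\Lambda\mu\varrho^{-3})$, which is negligible. The other terms on the right are $O(\varrho^{5/2}/(|\Omega|+\varrho^{3/2}))$. By \eqref{star}, the last denominator is comparable with the one in \eqref{detune}. Hence
\[
\mu\Big|\int_0^tY_\nu\,dt\Big|\le P\Lambda\varrho^{5/2}|\log\varrho| .
\]
Only these $\nu$ contribute to $\one\cdot\dot I$, and $\one\cdot F=0$. By conservation of mass,
\[
\|w(t)\|_2^2\le P\Lambda\varrho^{5/2}|\log\varrho|\le\varrho^2/4
\]
if $B_3$ is large. Projecting $\dot I$ onto $E^\perp$, and including the terms with $\nu\cdot\one=0$, we also get
\begin{equation}\label{perp}
|I-p-j|\le P\Lambda\varrho^2 .
\end{equation}

\smallskip\noindent{\it The transverse velocity.} Let $\tilde p=p-\chi(p)v/\chi(v)$. Then $\dot\xi=\tilde p+O(P\mu)$ and $d\tilde p/dt=O(P\mu)$. Since $\tilde p(0)=O(\sqrt\mu)$, we have $|\tilde p|\le P\sqrt\mu$ for $t\le\mu^{-1/2}$. For later times the same bound follows by integrating $\dot\xi$ over $[t-\mu^{-1/2},t]$, because $|\xi|\le C$. As $p^\perp=\Pi_\s\tilde p$, this bounds both $p^\perp$ and $\dot\xi$.

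\smallskip\noindent{\it The tangential velocity.} By \eqref{model}, $d\HH/dt=O(\mu^2)$. So $|I|^2$ changes by $O(\varrho^4+\Lambda\mu)$. Together with \eqref{perp} and $|p(0)|^2=1+O(\mu)$, this gives $|p|^2=1+O(P\Lambda\varrho^2)$. Since $p^\perp$ is negligible and $p\cdot v>0$, we get $|p-v|\le P\Lambda\varrho^2$. Therefore $|I-I^*(\s)|\le P\Lambda\varrho^2\le\varrho^{3/2}/2$ if $B_3$ is large.
\end{proof}

\subsection{Following the ridge}

Set $h=\frac12|\Pi_\s\xi|^2$.

\begin{lemma}\label{exit}
Let $t_*\ge0$ be the first time at which $h=\delta^2/2$, and suppose that $\s<\s_1$ on $[0,t_*]$. Then $h>\delta^2/2$ immediately after $t_*$.
\end{lemma}

\begin{proof}
Consider the function
\[
g=\xi\cdot p^\perp-\mu\,(\xi\cdot v)\,U .
\]
Both $g$ and $h$ are Lipschitz in $t$, and the identities below hold almost everywhere. Since $\Pi_\s\dot\xi=\Pi_\s\dot q=p^\perp+O(P\mu)$, Lemma \ref{boot} gives
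\begin{equation}\label{hdot}
\dot h=g+O(P\mu)=O(P\sqrt\mu).
\end{equation}
By \eqref{eqs} we have $\dot p=\mu F+O(P\mu\varrho)$. Hence
\[
\frac d{dt}(\xi\cdot p^\perp)=|p^\perp|^2+\mu\,\xi\cdot F-\mu(\xi\cdot v)(v\cdot F)+O(P\mu\varrho+nM^{-B_2}\mu).
\]
Moreover $\dot U=-F\cdot\dot q+O(P\mu)=-v\cdot F+O(P\varrho)$, and the derivative of $\xi\cdot v$ is negligible. So the second term of $g$ cancels the tangential force, and
\[
\dot g\ge\mu\,\xi\cdot F(I^*(\s),\gamma(\s)+\xi)-P\mu\varrho-CnM^{-B_2}\mu .
\]
By (c), for $B_2$ and $B_3$ large,
\begin{equation}\label{gdot}
\dot g\ge\mu/P\qquad\text{when }\ \delta^2/8\le h\le\delta^2/2 .
\end{equation}

We claim that $g(t_*)\ge\sqrt\mu/P$. If $h>\delta^2/8$ on $[0,t_*]$, this follows from \eqref{gdot} and from $g(0)=2\sqrt\mu\,h(0)+O(P\mu)$. Otherwise let $t_0<t_*$ be the last time at which $h=\delta^2/8$. Then \eqref{hdot} gives $g(t_0)\ge-P\mu$ and $t_*-t_0\ge1/(P\sqrt\mu)$, and the claim follows again from \eqref{gdot}.

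Since $\mu$ is negligible, the claim and \eqref{hdot} show that $h$ is strictly increasing near $t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drift}]
We show that for some $\xi_0\in\mathcal B$ the solution reaches $\s=\s_1$ while $h\le\delta^2/2$. Suppose not. Since $\dot\s\ge1/2$, each $\xi_0$ then has a time $t_*(\xi_0)$ as in Lemma \ref{exit}. By that lemma and continuous dependence on the data, $t_*$ is continuous on $\mathcal B$. It vanishes on $\partial\mathcal B$. So
\[
\xi_0\mapsto\delta\,\frac{\xi(t_*)}{|\Pi_0\xi(t_*)|}
\]
is a continuous retraction of $\mathcal B$ onto $\partial\mathcal B$, which contradicts Brouwer's theorem.

The solution just found reaches $\s_1$ at a time $t\le C\Lambda/\mu$. By \eqref{star} and (d), $|z_{k_*}(t)|^2-|z_{k_*}(0)|^2\ge c$. By \eqref{apriori}, the corresponding solution of \eqref{nls} has $\|u(0)\|_W\le\e$, and $|u_{k_*}|^2$ increases by $c\,\e^2$ within a time $C\Lambda\e^{-4}$. By \eqref{M} and \eqref{param}, $\Lambda\le L^{Cs}$ in case (S), and $\log\Lambda\le CL^{500\beta}$ in case (G).

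Finally, the symmetry $u\mapsto e^{\ii(ax-a^2t)}u(t,x-2at)$ with $a=k_0-k_*$ moves the mode $k_*$ to $k_0$. Since $|k_*|\le C$, it changes $\|\cdot\|_W$ by a bounded factor. It remains to apply the construction with a fixed fraction of $\e$ in place of $\e$.
\end{proof}

\appendix

\section{Filling a closed walk}

\begin{lemma}\label{disc}
Let $(p_l)_{l\in\Z/N\Z}$, $N\ge4$, be a closed walk in a simple graph, with $p_{l+2}\ne p_l$ for all $l$. Add vertices $d_l$, $l\in\Z/N\Z$, and $d_*$, and join $d_l$ to $p_l$, $p_{l+1}$, $d_{l+1}$ and $d_*$. The new triangles are exactly
\[
(p_l,p_{l+1},d_l),\qquad(p_{l+1},d_{l+1},d_l),\qquad(d_l,d_{l+1},d_*),
\]
and their sum is the walk. Given angles on the walk and fluxes in these triangles with the same total, there are angles on the new edges which produce these fluxes. They can be chosen linear in the data and bounded by $CN$ times the largest datum.
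\end{lemma}

\begin{proof}
The cycle $(d_l)$ has no chords and length at least four. The old neighbours of $d_l$ are $p_l$ and $p_{l+1}$, and the only one shared with $d_{l+1}$ is $p_{l+1}$. This gives the list. Each new edge occurs in it once in each direction, which gives the sum.

Put angle zero on all edges $p_ld_l$ and on $d_1d_*$. The first family of triangles determines the angles on $p_{l+1}d_l$, and the second those on $d_ld_{l+1}$. The third, for $l=1,\dots,N-1$, determines successively those on $d_{l+1}d_*$. The last flux is correct because the totals agree.
\end{proof}

\section{Choice of the Fourier modes}

\begin{lemma}\label{sites}
There are integers $\kappa_1,\kappa_2,\dots$, with $|\kappa_a|\le Ca^{48}$, with the following property. For any finite simple graph on the vertices $1,2,\dots$, the integers $k_e=\kappa_a-\kappa_b$ attached to the oriented edges $e=(a,b)$ are distinct. The resonant sextic monomials with these indices are the products of actions and the monomials $\prod_ez_{k_e}\bar z_{-k_e}$, where $e$ runs over the sides of an oriented triangle.
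\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of non-zero polynomials in $\kappa_1,\kappa_2,\dots$ of degree at most two, with integer coefficients whose absolute values add up to at most $24$. We choose the $\kappa_a$ inductively so that no element of $\mathcal P$ vanishes. There are $O(a^{48})$ elements whose last variable is $\kappa_a$. The leading coefficient in $\kappa_a$ of each of them is an element of $\mathcal P$ in the earlier variables, so its value is not zero. Thus each of them excludes at most two values of $\kappa_a$, and some $|\kappa_a|\le Ca^{48}$ is allowed. In particular the $k_e$ are distinct.

Take a resonant sextic monomial, and let $\ell_e$ be the exponent of $z_{k_e}$ minus that of $\bar z_{k_e}$. Then $\sum|\ell_e|\le6$ and
\[
\sum_{(a,b)}\ell_{(a,b)}(\kappa_a-\kappa_b)=0,\qquad\sum_{(a,b)}\ell_{(a,b)}(\kappa_a-\kappa_b)^2=0 .
\]
By our choice, both are polynomial identities. The coefficient of $\kappa_a\kappa_b$ in the second gives $\ell_{(a,b)}=-\ell_{(b,a)}$. The first then says that $\ell$ is a divergence-free integer flow, and it uses at most three edges, counted with multiplicity. In a simple graph such a flow is zero or an oriented triangle. In the first case the monomial is a product of actions. In the second $\sum|\ell_e|=6$, so $\ell$ determines the monomial. Conversely, the monomial of a triangle satisfies both relations.
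\end{proof}

\end{document}
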